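\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\St}{\mathrm{St}}
\newcommand{\GL}{\mathrm{GL}}
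\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GSp}{\mathrm{GSp}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\grade}{grade}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\title{Level raising for $p$-adic automorphic forms on odd orthogonal groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a definite special orthogonal group in an odd number of variables.
We show that a $p$-adic eigenform on $G$ whose Satake parameter at a place
$v\nmid p$ is that of the trivial representation lies in the closure of the
classical forms which are Steinberg at $v$. There is no condition on $p$, on
the slope, or on the residual eigensystem. If $G$ is split above $p$, we deduce
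that every automorphic representation of $G$ is congruent modulo $p$ to one
which is Steinberg at $v$, for a set of places $v$ of positive density.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\textbf{Context.} Ribet \cite{Rib84} proved that a weight two newform with
irreducible mod $p$ representation and with $a_l^2\equiv(l+1)^2$ modulo $p$ is
congruent to a form which is new at $l$. For a $p$-adic eigenform, the
corresponding condition at $l$ can hold as an equality. Paulin conjectured that
the form then lies in a family which is generically Steinberg at $l$, and Newton
proved results of this kind for quaternion algebras \cite{New11,New16}. Both
questions make sense for any reductive group. One starts with a form whose
Satake parameter at $v$ agrees, modulo $p$ or exactly, with that of the trivial
representation, and one looks for forms which are Steinberg at $v$.

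When the local group has rank one, strong approximation supplies the required
form of Ihara's lemma; see \cite{BG06} and \cite{Zha25} for the two questions on
$\mathrm{U}(3)$. In higher rank, Sorensen \cite{Sor06} used the same input to
produce congruent forms with more parahoric fixed vectors, notably on inner
forms of $\GSp_4$, but these need not be Steinberg. For unitary groups one can
reach the Steinberg representation using the cohomology of Shimura varieties,
under genericity or other hypotheses \cite{Tho14,Tho22,Yan25}. Automorphy
lifting theorems give another method, under conditions on the residual Galois
representation \cite{Gee11,Sor09,ANT20}. For simple groups of higher rank outside
type $A$, we know of no result which reaches the Steinberg representation without
a condition of this kind.

\textbf{Results.} We settle the $p$-adic question, for the completed Hecke
algebra, on odd orthogonal groups of every rank. Let $F$ be a totally real field,
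let $V$ be a totally definite quadratic space over $F$ of dimension
$n=2r+1\geq3$, and let $G=\SO(V)$. Let $p$ be any prime. A $p$-adic automorphic
form of tame level $K^p$ is a continuous function on
$G(F)\backslash G(\A_F^\infty)/K^p$ with values in a finite extension of $\Q_p$.
Let $v\nmid p$ be a finite place at which $G$ is split, and suppose that the
factor of $K^p$ at $v$ is an Iwahori subgroup. We write $\T$ for the completed
Hecke algebra of tame level $K^p$, and $\T^{\St}$ for the quotient which acts
faithfully on the classical forms of weight zero which are Steinberg at $v$
(see \S\ref{sec_group}).

\begin{introthm}\label{thmA}
Let $f\neq0$ be a $p$-adic automorphic form of tame level $K^p$ on which $\T$
acts by a character $x$. Suppose that $f$ is spherical at $v$, and that the
spherical Hecke algebra at $v$ acts on $f$ as it does on the trivial
representation. Then $x$ factors through $\T^{\St}$.

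In particular, there is an automorphic representation $\Pi$ of $G(\A_F)$, of
weight zero and tame level $K^p$, such that $\Pi_v$ is the Steinberg
representation and the Hecke eigenvalues of $\Pi$ are congruent to $x$.
\end{introthm}

The form $f$ need not have finite slope, and $x$ may be endoscopic or congruent
to an Eisenstein system. For $r=2$, the group $G$ is an inner form of
$\mathrm{PGSp}_4$.

The proof uses neither Galois representations nor Shimura varieties. It takes
place in completed homology, a module over the Iwasawa algebra $\Lambda$ of an
open subgroup of $G(F\otimes\Q_p)$. We raise the level one simple root at a time.
An identity of Reidemeister torsion type shows that if a step fails, then a
certain homology group of a lattice $\Gamma\subset G(F_v)$ has codimension at
most one over $\Lambda$. It is therefore enough to prove a higher Ihara lemma up
to modules of larger codimension. This is Theorem \ref{thm_ihara}. To prove it,
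we let $\Gamma$ act on the linear forms on $V$ in one residue class modulo $p$.
The stabilisers are lattices in smaller orthogonal groups, and an
$\ell^2$-estimate shows that their homology is torsion. This gives an equation
for the characteristic variety which involves only the variables belonging to
one hyperplane. Since every residue class gives such an equation, the
codimension is at least three.

The deduction of level raising from the concentration of the homology of a
$p$-adic group is due to Thorne \cite{Tho14}, as is the use of a non-classical
point at which a level-raising congruence becomes an equality \cite{Tho22}.
Level raising is related to Reidemeister torsion, for hyperbolic $3$-manifolds,
in \cite{CV19}. Our spectral sequence is the usual one from homological stability
(compare \cite{Vog82}), and the local algebra in \S\ref{sec_hecke} is a version
in families of Rodier's description of regular principal series \cite{Rod81}.

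\textbf{Applications.} Points to which Theorem \ref{thmA} applies can be found
in every residual eigensystem. This gives congruences between classical forms.

\begin{introthm}\label{thmB}
Suppose that $G$ is split at the places above $p$, and let $\pi$ be any
automorphic representation of $G(\A_F)$. Let $S$ be a finite set of finite places
which contains those above $p$, those where $G$ or $\pi$ is ramified, and at
least one place not dividing $p$. Then for every $v$ in a set of places of
positive density, there is an automorphic representation $\Pi$ of $G(\A_F)$ with
the following properties:
\begin{enumerate}
\item $\Pi$ has weight zero and is unramified outside $S\cup\{v\}$.
\item $\Pi_v$ is the Steinberg representation.
\item The Hecke eigenvalues of $\Pi$ and $\pi$ outside $S\cup\{v\}$ are congruent.
\end{enumerate}
\end{introthm}

Theorem \ref{thmB} uses the Galois representations attached to automorphic forms
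on $G$. It therefore relies on the endoscopic classification, and on the twisted
weighted fundamental lemma, for which see \cite{HD26}.

Neither theorem controls the level of $\Pi$ at $p$. We also do not prove the mod
$p$ statement at a prescribed place $v$. Our $\ell^2$-estimates give information
only after inverting $p$, so we need a characteristic zero point at which the
condition at $v$ holds exactly.

\textbf{Notation.} We fix an isomorphism $\overline{\Q}_p\cong\mathbf{C}$.
Congruences are taken modulo the maximal ideal of $\overline{\Z}_p$. We write $q$
for the cardinality of the residue field at $v$, and $\varpi_v$ for a
uniformiser. The coefficient field $E$ is a sufficiently large finite extension
of $\Q_p$, containing $q^{1/2}$, with ring of integers $\cO$, uniformiser
$\varpi$ and residue field $\F$. We set $G_v=G(F_v)$, $G_p=G(F\otimes\Q_p)$ and
$[j]=\{1,\dots,j\}$.

Induction is smooth and unnormalised. If $Q$ is a parabolic subgroup of a
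reductive group $H$ over $F_v$, then $\delta_Q$ is the absolute value of the
determinant of its action on the Lie algebra of its unipotent radical. Thus the
trivial representation is a quotient of $\Ind_Q^H\delta_Q$. For $1\le a\le r$,
$P_a\subset G_v$ is the stabiliser of an isotropic subspace of dimension $a$. Its
Levi quotient is $\GL_a\times\SO_{n-2a}$, and $\delta_{P_a}=|\det|^{n-a-1}$.

\section{Modules over Iwasawa algebras}\label{sec_iwasawa}

For a finitely generated module $N$ over a Noetherian ring $R$, let $\grade N$ be
the least $i$ such that $\Ext^i_R(N,R)\neq0$. If $R$ is Auslander regular, then
the following statements hold \cite{Bjo89,Lev92}.
\begin{itemize}
\item[(A1)] The grade of an extension is the minimum of the grades of its two
ends, and $\grade\Ext^i_R(N,R)\geq i$.
\item[(A2)] Let $\cQ^c$ be the quotient of the category of modules of grade
$\geq c$ by those of grade $>c$. Every object of $\cQ^c$ has finite length.
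\item[(A3)] If $\grade N=c$, then every non-zero submodule of $\Ext^c_R(N,R)$ has
grade $c$.
\end{itemize}

\begin{lemma}\label{lem_krull}
Let $R$ be Auslander regular, let $\eta$ be a central element of its Jacobson
radical, and let $N\ne0$ be finitely generated. Then
$\grade N/\eta N\leq\grade N+1$, with equality if $\eta$ is injective on $N$.
\end{lemma}
\begin{proof}
Let $c=\grade N$. Suppose that $\eta$ is injective. Then $N/\eta N$ has length
zero in $\cQ^c$. Moreover $\Ext^{c+1}(N/\eta N,R)$ contains
$\Ext^c(N,R)/\eta$, which is non-zero by Nakayama's lemma. This gives the
equality. In general, let $N'$ be the $\eta$-power torsion in $N$. If $N'$ has
grade $c$, then so does $N/\eta N$, because $N'$ embeds in $N/\eta^iN$ for large
$i$. Otherwise we apply the first case to $N/N'$.
\end{proof}

Let $K$ be a uniform pro-$p$ group and let $\Lambda=\cO[[K]][1/p]$. This is an
Auslander regular domain \cite{Ven02}. We write $\cD$ for its skew field of
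fractions. Let $B=\Lambda[z_1,\dots,z_s]$ and $\wh B=\Lambda[[z_1,\dots,z_s]]$,
where the variables are central. Then $\wh B$ is Auslander regular and flat over
$B$ \cite{LvO96}. We write $\wh N=N\otimes_B\wh B$. If $N$ is a $B$-module which
is finitely generated over $\Lambda$, then the Koszul resolution gives a natural
isomorphism
\begin{equation}\label{eq_ext}
\Ext^{i+s}_B(N,B)\cong\Ext^i_\Lambda(N,\Lambda),\qquad\text{whence}\qquad
\grade_{\wh B}\wh N\geq s+\grade_\Lambda N .
\end{equation}

Subgroups of $K$ act on $\Lambda$ and $\cD$ by left multiplication, and
$\otimes_\Gamma$ denotes coinvariants for the diagonal action.

\begin{proposition}\label{prop_luck}
Let $\Gamma\subset K$ be a finitely generated subgroup, and let $\phi,\phi'$ be
endomorphisms of a free $\Q[\Gamma]$-module $P$ of finite rank. If
$\ker\phi\subset\ker\phi'$ on $P\otimes_\Gamma\ell^2(\Gamma)$, then the same is
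true on $P\otimes_\Gamma\cD$.
\end{proposition}
\begin{proof}
Given a matrix over $\Q[\Gamma]$, consider its ranks in the regular
representations of the groups $K/K^{p^i}$, divided by $[K:K^{p^i}]$. They tend to
its von Neumann rank by L\"uck's theorem \cite{Luc94}, and to its rank over $\cD$
by Harris's theorem \cite[Theorem 2.1]{BLLS14}. Apply this to $\phi$ and to
$(\phi,\phi')$.
\end{proof}

Let $\fk$ be the Lie lattice of $K$, and suppose that $[\fk,\fk]\subset p^2\fk$.
The graded ring of $\F[[K]]$ is the polynomial ring $\Sym(\fk/p\fk)\otimes\F$.
Let $N$ be a finitely generated $\Lambda$-module, and choose a finitely generated
$\cO[[K]]$-submodule $N^\circ$ with $N^\circ[1/p]=N$. We write $\Ch(N)$ for the
support of the graded module of $N^\circ/\varpi$. It does not depend on
$N^\circ$, and for an extension it is the union of the sets attached to the two
ends. The grade of $N^\circ/\varpi$ over $\F[[K]]$ is the codimension of $\Ch(N)$
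\cite[\S5]{AB06}. By Nakayama's lemma, applied to the Ext groups of $N^\circ$,
\begin{equation}\label{eq_ch}
\grade_\Lambda N\geq\operatorname{codim}\Ch(N).
\end{equation}
We will bound this codimension using the next lemma.

\begin{lemma}\label{lem_hyperplanes}
Let $L$ be a free module of finite rank over a finite commutative
$\F_p$-algebra $R$. Let $\cE=\wedge^2_RL$, and for each surjective linear form
$\varphi:L\to R$, let $\cE_\varphi=\wedge_R^2\ker\varphi$. Let $\mathfrak P$ be a
prime ideal of $\Sym_{\F_p}(\cE)\otimes\F$ which has non-zero intersection with
$\Sym_{\F_p}(\cE_\varphi)\otimes\F$ for every $\varphi$. Then $\mathfrak P$ has
height at least $3$.
\end{lemma}
\begin{proof}
For an $\F_p$-subspace $U\subset\cE$, let $d(U)$ be $\dim U$ minus the
transcendence degree of the ring generated by $U$ modulo $\mathfrak P$. Then $d$
is increasing, $d(\cE)$ is the height of $\mathfrak P$, and
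\[ d(U+U')+d(U\cap U')\geq d(U)+d(U'). \]
Hence each $U$ has a smallest subspace $U^\flat$ with $d(U^\flat)=d(U)$. By
hypothesis $d(\cE_\varphi)\geq1$ for all $\varphi$.

Suppose that $d(\cE)\leq2$, and choose $0\neq\omega\in\cE^\flat$. We regard
$\omega$ as an alternating form on the dual of $L$. If
$\omega(\varphi,\psi)\neq0$, then $\omega\notin\cE_\varphi+\cE_\psi$. It follows
that $d(\cE_\varphi+\cE_\psi)=1$, and hence that
\[ \cE_\varphi^\flat=(\cE_\varphi+\cE_\psi)^\flat=\cE_\psi^\flat. \]
Fix a basis of the dual of $L$. Choose a basis vector $\varphi$ with
$\omega(\varphi,\cdot)\neq0$, and choose $0\neq\omega'\in\cE_\varphi^\flat$. There
are basis vectors $\psi_1,\psi_2$ with $\omega(\varphi,\psi_1)\neq0$ and
$\omega'(\psi_2,\cdot)\neq0$. At least one $\psi$ among $\psi_1$, $\psi_2$ and
(if these are distinct) $\psi_1+\psi_2$ has both properties. The first property
gives $\omega'\in\cE_\psi$, which contradicts the second.
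\end{proof}

\section{The Hecke algebra near the trivial representation}\label{sec_hecke}

Let $I\subset G_v$ be an Iwahori subgroup and let $\cH$ be its Hecke algebra over
$E$. We use the Bernstein presentation \cite{Lus89}. The cocharacter lattice $X$
has a basis $\lambda_1,\dots,\lambda_r$ for which the simple coroots are
$\alpha_i=\lambda_i-\lambda_{i+1}$ ($i<r$) and $\alpha_r=2\lambda_r$. Let $W$ be
the Weyl group, with simple reflections $s_i$ and longest element $w_0=-1$. The
algebra $\cH$ is generated by $T_1,\dots,T_r$, where $(T_i-q)(T_i+1)=0$, and by
$\cA=E[X]$. The latter has a basis $\theta_\mu$, with
$\theta_\mu=q^{-\ell(\mu)/2}T_\mu$ for dominant $\mu$, and
\[ T_i\theta_\mu-\theta_{s_i\mu}T_i
=(q-1)\frac{\theta_\mu-\theta_{s_i\mu}}{1-\theta_{-\alpha_i}}. \]
We choose positivity so that $\ell(w\mu)=\ell(w)+\ell(\mu)$ for $w\in W$ and
dominant $\mu$. The centre $Z=\cA^W$ is a polynomial ring in $r$ variables.

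We call a character of $\cA$ a weight. The trivial representation has $T_i=q$,
and its weight $\nu_0$ satisfies $\nu_0(\theta_{\alpha_i})=q$. Let $\fz\subset Z$
be the corresponding maximal ideal, let $\wh Z$ be the completion at $\fz$, and
let $\wh\cH=\cH\otimes_Z\wh Z$. Since $\nu_0$ has trivial stabiliser in $W$, we
have $\cA\otimes_Z\wh Z=\prod_{w\in W}\wh Ze_w$, where $e_w$ is the idempotent
belonging to $w\nu_0$. Define $\eps_i\in\wh Z$ by
$\eps_ie_1=(\theta_{\alpha_i}-q)e_1$. Then $\wh Z=E[[\eps_1,\dots,\eps_r]]$, and
$\eps_ie_w=(\theta_{w\alpha_i}-q)e_w$ for all $w$. We set
$\eps_A=\prod_{i\in A}\eps_i$ and $D(w)=\{i: w\alpha_i<0\}$.

\begin{proposition}\label{prop_order}
There is an embedding of $\wh\cH$ in the algebra of $W\times W$ matrices over
$\wh Z$ which sends $e_w$ to the matrix unit $\mathsf E_{w,w}$ and has image
\[ \bigoplus_{w,w'}\wh Z\,\eps_{D(w')\setminus D(w)}\mathsf E_{w,w'}. \]
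\end{proposition}
\begin{proof}
The elements $\tau_i=T_i-(q-1)(1-\theta_{-\alpha_i})^{-1}$ of $\wh\cH$ satisfy the
braid relations, as well as $\tau_ie_w=e_{s_iw}\tau_i$ and
\begin{equation}\label{eq_tau}
\tau_i^2=\frac{(q-\theta_{\alpha_i})(q-\theta_{-\alpha_i})}
{(1-\theta_{\alpha_i})(1-\theta_{-\alpha_i})}.
\end{equation}
Define $\tau_u$ for $u\in W$ using a reduced expression. The elements $\tau_ue_w$
form a $\wh Z$-basis of $\wh\cH$. By \eqref{eq_tau}, $\tau_i^2e_w$ is a unit
multiple of $\eps_ke_w$ if $w^{-1}\alpha_i=\pm\alpha_k$, and a unit multiple of
$e_w$ otherwise. In the first case $D(w)$ and $D(s_iw)$ differ by the element $k$,
and in the second they are equal. Let $\wh\cH$ act on $\wh\cH e_1$, with its basis
$(\tau_we_1)$. A minimal gallery crosses each wall at most once, so
$\tau_{ww'^{-1}}e_{w'}$ acts by a unit multiple of
$\eps_{D(w')\setminus D(w)}\mathsf E_{w,w'}$.
\end{proof}

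For $A\subset[r]$, let $w_A$ be the longest element of the group $W_A$ generated
by the $s_i$ with $i\in A$. Then $D(w_A)=A$, and we write $A$ in place of $w_A$ in
subscripts. Let $N$ be a right $\wh\cH$-module, and let $N_A=Ne_A$. For
$i\notin A$, right multiplication by $\eps_i\mathsf E_{A,A\cup i}$ and by
$\mathsf E_{A\cup i,A}$ defines maps
\[ a_i:N_A\to N_{A\cup i},\qquad b_i:N_{A\cup i}\to N_A. \]
We have $a_ib_i=b_ia_i=\eps_i$, and maps with different indices commute. For
$0\le j\leq r$, let
\[ C^{(j)}_k(N)=\bigoplus_{A\subset[j],\ |A|=k}N_A. \]
With the usual Koszul signs, $\partial=\sum_{i\le j}\pm b_i$ and
$d=\sum_{i\le j}\pm c_ia_i$ are differentials for any $c_1,\dots,c_j\in E^\times$,
and
\begin{equation}\label{eq_laplace}
\partial d+d\partial=c_1\eps_1+\dots+c_j\eps_j .
\end{equation}
The complex defined by $d$ is independent of the $c_i$, up to isomorphism.

Recall that $\pi\mapsto\pi^I$ is an equivalence from the category of smooth
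representations of $G_v$ generated by their $I$-fixed vectors to the category of
$\cH$-modules, with inverse $E[G_v/I]\otimes_\cH-$ \cite{Bor76}.

\begin{proposition}\label{prop_koszul}
For $1\le j\le r$ there is a left $\wh\cH$-module $Y_j$ such that
$H_k(C^{(j)}(N),\partial)=\Tor_k^{\wh\cH}(N,Y_j)$, and the following statements
hold.
\begin{enumerate}
\item $Y_r$ is the trivial character.
\item If $j<r$, there is $\eta$ in the maximal ideal of $\wh Z$, injective on
$Y_j$, such that $Y_j/\eta Y_j$ is a direct summand of $\pi^I\otimes_Z\wh Z$. Here
$\pi=\Ind_{P_{j+1}}^{G_v}(\delta_{P_{j+1}}\otimes\sigma)$ for a smooth
representation $\sigma$ of $\SO_{n-2j-2}(F_v)$, and $\pi$ is generated by finitely
many $I$-fixed vectors.
\end{enumerate}
\end{proposition}
\begin{proof}
The complex $C^{(j)}(\wh\cH)$ consists of projective left modules. By Proposition
\ref{prop_order}, $e_wC^{(j)}(\wh\cH)$ is the Koszul complex over $\wh Z$ of the
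sequence whose $i$-th term is $1$ if $i\in D(w)$ and $\eps_i$ otherwise. Thus
$C^{(j)}(\wh\cH)$ is a resolution of
\[ Y_j=\wh\cH e_1\Big/\sum_{i\leq j}\wh\cH\tau_ie_1, \]
and $Y_j$ is free of rank $[W:W_{[j]}]$ over $\wh Z/(\eps_1,\dots,\eps_j)$. On a
vector on which $\theta_{\alpha_i}=q$, we have $\tau_i=T_i-q$. This proves (1).

Suppose that $j<r$, and define $\eta$ by
$\eta e_1=(\theta_{\lambda_1}-\nu_0(\theta_{\lambda_1}))e_1$. It is non-zero
modulo $(\eps_1,\dots,\eps_j)$. Let $\cH_j$ be the algebra generated by $\cA$ and
$T_1,\dots,T_j$. It acts on
\[ \cA'=\cA/(\theta_{\lambda_i}-\nu_0(\theta_{\lambda_i}):i\leq j+1), \]
with each $T_i$ acting by $q$. Let $Y=\cH\otimes_{\cH_j}\cA'$. The completion of
$\cA'$ at $\nu_0$ gives a direct summand of $Y\otimes_Z\wh Z$. This summand is a
quotient of $Y_j/\eta Y_j$, and both are free of rank $[W:W_{[j]}]$ over
$\wh Z/(\eps_1,\dots,\eps_j,\eta)$. They are therefore isomorphic.

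Induction of Hecke modules corresponds to parabolic induction \cite[\S8]{BK98},
and $P_{j+1}$ is conjugate to its opposite. Hence $Y=\pi^I$, where
$\pi=\Ind_{P_{j+1}}^{G_v}(\psi\otimes\sigma)$ for a character $\psi$ of
$\GL_{j+1}(F_v)$. As $Y$ has the trivial character as a quotient, we must have
$\psi=\delta_{P_{j+1}}$.
\end{proof}

There are two anti-involutions of $\cH$ to consider. The first is
$[IgI]^*=[Ig^{-1}I]$. The second, $h\mapsto h^\bullet$, fixes each $T_i$ and each
$\theta_\mu$; it exists by the presentation above.

\begin{lemma}\label{lem_involution}
\begin{enumerate}
\item We have $h^*=T_{w_0}h^\bullet T_{w_0}^{-1}$ for all $h\in\cH$.
\item There are units $u_A\in\wh Z^\times$ such that
$\mathsf E_{A\cup i,A}^\bullet=u_{A\cup i}u_A^{-1}\eps_i\mathsf E_{A,A\cup i}$
for $i\notin A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $w_0=-1$, the element $T_{w_0}$ commutes with each $T_i$, and
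$T_{w_0}T_\mu=T_{-\mu}T_{w_0}$ for dominant $\mu$. This gives (1). The involution
$\bullet$ fixes each $e_w$, so by Proposition \ref{prop_order} we have
$\mathsf E_{A,\emptyset}^\bullet=u_A\eps_A\mathsf E_{\emptyset,A}$ for a unit
$u_A$. Now apply $\bullet$ to the identity
$\mathsf E_{A\cup i,A}\mathsf E_{A,\emptyset}=\mathsf E_{A\cup i,\emptyset}$.
\end{proof}

The last lemma of this section is over $\mathbf C$. If $\gamma$ is a coroot, then
$\theta_\gamma$ has rational coefficients.

\begin{lemma}\label{lem_tempered}
Let $w\in W$, and suppose that $\beta=w\alpha_i$ is positive. Let
\[ \Phi=\prod_\gamma(\theta_\gamma-1)
\prod_{\gamma\notin\{w\alpha_1,\dots,w\alpha_r\}}(\theta_\gamma-q), \]
where $\gamma$ runs over coroots. Then $\Phi^{|W|}$ annihilates the kernel of
$\theta_\beta-q$ on $\ell^2(G_v/I)$.
\end{lemma}
\begin{proof}
The space $\ell^2(G_v/I)$ is a direct integral of tempered modules of dimension at
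most $|W|$. It suffices to show that a tempered module has no weight $\nu$ with
$\nu(\theta_\beta)=q$ and $\nu(\Phi)\neq0$. Suppose that it has one. The set
$\Sigma=\{\gamma:\nu(\theta_\gamma)=q\}$ contains $\beta$ and is part of a basis
of the coroot system. If $u\in W$ preserves the sign of every element of $\Sigma$,
then $u\nu$ is also a weight, by \eqref{eq_tau}. Casselman's criterion gives
$|u\nu(\theta_\mu)|\leq1$ for all dominant $\mu$. The linear form
$\mu\mapsto\log|\nu(\theta_\mu)|$ is therefore non-positive on the closed cone
which is cut out by the walls of $\Sigma$ and contains the dominant chamber.

Let $y$ be the vector in the span of $\Sigma$ with $(y,\beta)=1$ and
$(y,\gamma)=0$ for the other $\gamma\in\Sigma$. It lies in this cone, as $\beta$
is positive. Distinct elements of $\Sigma$ have non-positive inner products, so
$y$ is a non-negative combination of them. The linear form is thus positive at
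$y$, a contradiction.
\end{proof}

\section{The definite orthogonal group}\label{sec_group}

Let $K^p=I\times K^{p,v}$ be a tame level. Let $S$ be a finite set of finite
places, containing $v$ and the places above $p$, outside which $K^p$ is a product
of hyperspecial subgroups. Let $\cC$ be the space of continuous functions
$G(F)\backslash G(\A_F^\infty)/K^p\to E$. We define $\T$ to be the inverse limit,
over open compact subgroups $K'\subset G_p$, of the $\cO$-algebras generated by
the spherical Hecke operators outside $S$ on $\cC^{K'}$. It acts on $\cC$,
commuting with $\cH$ and $G_p$. We define $\T^{\St}$ in the same way, using the
subspace of $\cC^{K'}$ on which $\cH$ acts as it does on the line $\St^I$.

Choose an $\cO_F\otimes\Z_p$-lattice $L_p$ in $V\otimes\Q_p$, and identify
$\wedge^2V$ with the Lie algebra of $G$. Let $\fk=p^m\wedge^2L_p$, where $m$ is so
large that $[\fk,\fk]\subset p^2\fk$ and $\fk L_p\subset p^2L_p$. Then
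$K=\exp\fk$ is a uniform open subgroup of $G_p$ which acts trivially on
$L_p/pL_p$. We use the notation of \S\ref{sec_iwasawa} for this $K$.

As $G(F)$ is dense in $G_p$, the finite set
$G(F)\backslash G(\A_F^{\infty,v})/K^{p,v}K$ has representatives $g_i$ with
trivial $p$-component. The groups $\Gamma_i=G(F)\cap g_iK^{p,v}Kg_i^{-1}$ embed in
$K$, and are torsion-free cocompact lattices in $G_v$. The continuous dual of
$\cC$ is
\[ M=\bigoplus_iE[G_v/I]\otimes_{\Gamma_i}\Lambda. \]
It is a free right $\Lambda$-module of finite rank, with commuting right actions
of $\cH$ and $\T$. Since $E[G_v/I]$ is free over $E[\Gamma_i]$ and flat over
$\cH$, we have
\begin{equation}\label{eq_tor}
\Tor_k^\cH(M,\pi^I)=\bigoplus_iH_k(\Gamma_i,\pi\otimes\Lambda)
\end{equation}
for any $\pi$ generated by $\pi^I$. This is finitely generated over $\Lambda$ if
$\pi^I$ is finitely generated over the Noetherian ring $\cH$. The chain complex of
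the building is a projective resolution of the trivial representation
$\mathbf 1$, and its top cycles are the harmonic chains. Therefore
\begin{equation}\label{eq_top}
\Tor_r^\cH(M,\mathbf 1)=M^{\St},
\end{equation}
the submodule on which $\cH$ acts as on $\St^I$ (see \cite[\S6]{Bor76}). The
kernel of $\T\to\T^{\St}$ annihilates $M^{\St}$, because it annihilates the image
of $M^{\St}$ in the dual of each of the semisimple $\cH$-modules $\cC^{K'}$.

\begin{lemma}\label{lem_selfdual}
Regard $\Hom_\Lambda(M,\Lambda)$ as a right module using inversion in $K$. There
is an isomorphism $\Hom_\Lambda(M,\Lambda)\cong M$ under which the transpose of
$h\in\cH$ corresponds to $h^\bullet$, and the transpose of $t\in\T$ corresponds
to $t$.
\end{lemma}
\begin{proof}
The standard pairings on functions on the finite sets
$G(F)\backslash G(\A_F^\infty)/K^pK'$, for $K'$ normal in $K$, give an isomorphism
under which transposition inverts double cosets. Spherical double cosets are their
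own inverses, since $w_0=-1$. We compose this isomorphism with $T_{w_0}$ and apply
Lemma \ref{lem_involution}(1).
\end{proof}

\section{A higher Ihara lemma}

In this section $\Gamma$ is one of the groups $\Gamma_i$. We prove the following
result.

\begin{theorem}\label{thm_ihara}
Let $\pi$ and $k$ be as in one of the following cases:
\begin{enumerate}
\item $\pi=\Ind_{P_a}^{G_v}(\delta_{P_a}\otimes\sigma)$, where $2\leq a\leq r$ and
$\sigma$ is any smooth representation of $\SO_{n-2a}(F_v)$, and $k\leq a-2$.
\item $\pi=\mathbf 1$ and $k\leq r-1$.
\end{enumerate}
Then every finitely generated $\Lambda$-submodule of
$H_k(\Gamma,\pi\otimes\Lambda)$ has grade at least $3$.
\end{theorem}

Every $F$-subspace $U\subset V$ is non-degenerate, so $\SO(U)$ is a subgroup of
$G$. We write $U_v=U\otimes_FF_v$, $H=\SO(U_v)$ and $\Gamma_U=\Gamma\cap H$. Then
$\Gamma_U$ is a torsion-free cocompact lattice in $H$. The group
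$K_U=K\cap\SO(U\otimes\Q_p)$ is uniform, and its Lie lattice is the direct summand
$p^m\wedge^2(L_p\cap(U\otimes\Q_p))$ of $\fk$. We write $\Lambda_U\subset\cD_U$
for the rings attached to $K_U$. Let us say that a smooth representation $\pi$ of
$H$ is \emph{negligible} if $H_*(\Gamma_U,\pi\otimes\cD_U)=0$.

Suppose that $\dim U\geq3$, and let $Y\subset U_v$ be an isotropic subspace of
dimension $b\geq1$. Let $Q_Y=L_YN_Y$ be its stabiliser in $H$. Let $z_Y$ be the
central element of $L_Y$ which acts by $\varpi_v$ on $Y$ and trivially on
$Y^\perp/Y$. Then $\delta_{Q_Y}(z_Y)=q^{-b(\dim U-b-1)}$.

\begin{lemma}\label{lem_contract}
Let $\tau$ be a smooth representation of $L_Y$ on which $z_Y$ acts by a rational
number $c$ with $0<c\leq\delta_{Q_Y}(z_Y)$. Then $\Ind_{Q_Y}^H\tau$ is negligible.
\end{lemma}
\begin{proof}
We omit the subscript $Y$. Let $\Omega=C_c^\infty(H,E)\otimes_{\Gamma_U}\cD_U$, a
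smooth representation of $H$ under right translation. Shapiro's lemma and the
exactness of $N$-coinvariants give
\[ H_*(\Gamma_U,\Ind_Q^H\tau\otimes\cD_U)=H_*(H,\Ind_Q^H\tau\otimes\Omega)
=H_*(L,\tau\delta_Q^{-1}\otimes\Omega_N). \]
Central elements act trivially on homology. It is therefore enough to show that
$z-\kappa$ is bijective on $\Omega_N$, where $\kappa=\delta_Q(z)/c\geq1$.

Let $J\subset H$ be a small open compact subgroup with an Iwahori decomposition,
and let $e_J$ be its idempotent. Then $(\Omega_N)^{J\cap L}$ is the direct limit of
copies of $\Omega^J$ under the operator $e_Jze_J$, and this operator induces $z$ on
the limit. So it suffices to show that $e_Jze_J-\kappa$ is injective on the
finite-dimensional $\cD_U$-vector space
$\Omega^J=\Q[H/J]\otimes_{\Gamma_U}\cD_U$. By Proposition \ref{prop_luck}, we may
check this on $\ell^2(H/J)$. There $z$ is an isometry and $e_J$ is an orthogonal
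projection. An element of the kernel is thus invariant under $z$, and it is zero
because $z$ generates an unbounded subgroup.
\end{proof}

\begin{lemma}\label{lem_restrict}
\begin{enumerate}
\item Let $\pi$ be as in Theorem \ref{thm_ihara}(1). If $U$ has codimension at most
$a-1$ in $V$, then $\pi|_H$ is negligible.
\item If $l$ is less than the Witt index of $U_v$, then $H_l(\Gamma_U,\cD_U)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $e$ be the codimension of $U$, and note that $\dim U\geq r+2$. We view
$\pi$ as the space of sections of an equivariant sheaf on the space of isotropic
$a$-dimensional subspaces $X\subset V_v$. We stratify this space by
$b=\dim(X\cap U_v)$, which satisfies $b\geq a-e\geq1$. Each stratum maps
$H$-equivariantly to the space of isotropic $b$-dimensional subspaces
$Y\subset U_v$, which is a finite union of compact orbits. Hence $\pi|_H$ has a
finite filtration with quotients $\Ind_{Q_Y}^H\tau_Y$, where $\tau_Y$ is the space
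of compactly supported sections over $\{X:X\cap U_v=Y\}$.

The group generated by $N_Y$ and $z_Y$ acts trivially on $Y^\perp/Y$, where the
orthogonal complement is now taken in $V_v$. It therefore fixes each such $X$, and
acts trivially on $X/Y$ and on $X^\perp/X$. It follows that $N_Y$ acts trivially on
$\tau_Y$, and that $z_Y$ acts by $q^{-b(n-a-1)}$. The inequality $b\geq a-e$ says
that $n-a\geq\dim U-b$, so Lemma \ref{lem_contract} applies.

(2) Let $r'$ be the Witt index. If $\dim U=2$ and $r'=1$, the assertion holds
because $\Gamma_U\neq1$. If $\dim U\geq3$, we use the smooth dual of the
Solomon--Tits complex \cite[Ch.~X]{BW00}:
\[ 0\to\St_H\to\Ind_{Q_{\min}}^H\delta_{Q_{\min}}\to\dots\to
\bigoplus_{Q\text{ maximal}}\Ind_Q^H\delta_Q\to\mathbf 1\to0. \]
Each proper parabolic subgroup $Q$ lies in some $Q_Y$, and
$\delta_Q(z_Y)=\delta_{Q_Y}(z_Y)$. By Lemma \ref{lem_contract}, the $r'$ middle
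terms are negligible. Thus
$H_l(\Gamma_U,\cD_U)=H_{l-r'}(\Gamma_U,\St_H\otimes\cD_U)$, which is zero for
$l<r'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_ihara}]
Let $N\subset H_k(\Gamma,\pi\otimes\Lambda)$ be finitely generated. We use the
notation of Lemma \ref{lem_hyperplanes} with $R=\cO_F/p$ and $L=L_p/pL_p$, so that
$\cE=\fk/p\fk$. Fix a surjective form $\varphi:L\to R$. Let $\mathcal X$ be the set
of linear forms $V\to F$ which are integral on $L_p$, reduce to $\varphi$, and have
a kernel of Witt index $r$ over $F_v$. These conditions are open and non-empty at
$p$ and at $v$, so $\mathcal X$ is non-empty by weak approximation. It is stable
under $\Gamma$.

The modules $E[\mathcal X^{i+1}]$ form a resolution of $E$. The stabiliser of a
tuple $(\varphi_0,\dots,\varphi_i)$ is $\Gamma_U$, where $U$ is the intersection of
the kernels of its members. Since $\Lambda$ is flat over $\Lambda_U$, we obtain a
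spectral sequence
\[ E^1_{i,l}=\bigoplus_{\Gamma\backslash\mathcal X^{i+1}}
H_l(\Gamma_U,\pi\otimes\Lambda_U)\otimes_{\Lambda_U}\Lambda
\ \Longrightarrow\ H_{i+l}(\Gamma,\pi\otimes\Lambda). \]
If $i+l=k$, then each $H_l(\Gamma_U,\pi\otimes\Lambda_U)$ is a torsion
$\Lambda_U$-module, by Lemma \ref{lem_restrict}. Indeed, in case (1) the
codimension of $U$ is at most $i+1\leq a-1$. In case (2), $U$ has codimension at
most $i$ in $\ker\varphi_0$, so $U_v$ has Witt index at least $r-i>l$.

It follows that $N$ has a finite filtration whose quotients are subquotients of
modules $\Lambda/g\Lambda$, where $0\neq g\in\cO[[K_U]]$ for one of these subspaces
$U$. We may assume that $\varpi\nmid g$. Then $\Ch(\Lambda/g\Lambda)$ is the zero
set of the principal symbol of $g$ modulo $\varpi$. Because
$U\subset\ker\varphi_0$, this symbol is a non-zero element of
$\Sym(\cE_\varphi)\otimes\F$. Every prime ideal in $\Ch(N)$ therefore has non-zero
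intersection with $\Sym(\cE_\varphi)\otimes\F$. As $\varphi$ was arbitrary, Lemma
\ref{lem_hyperplanes} and \eqref{eq_ch} show that $\grade N\geq3$.
\end{proof}

\section{Construction of the Steinberg family}

We now prove Theorem \ref{thmA}. Let $f\in\cC$ and $x$ be as in its statement, and
let $t$ be an element of the kernel of $\T\to\T^{\St}$. We must show that $x(t)=0$.

Let $s=r+1$, and write $Z=E[z_1,\dots,z_r]$ with $\fz=(z_1,\dots,z_r)$. We make $M$
into a $B$-module by letting $z_s$ act as $t-x(t)$, and we set $N=\wh M$. This is a
module over $\wh B$ and over $\wh\cH$. From now on, grades are taken over $\wh B$.
By \eqref{eq_ext} and Lemma \ref{lem_selfdual},
\begin{equation}\label{eq_dual}
\Ext^i_{\wh B}(N,\wh B)=0\quad(i\neq s),\qquad\Ext^s_{\wh B}(N,\wh B)\cong N,
\end{equation}
and under this isomorphism the transpose of $h\in\wh\cH$ is $h^\bullet$. By (A3),
every non-zero submodule of $N$ has grade $s$.

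Let $A\subset[r]$. In the finite length category $\cQ^s$ there is a Fitting
decomposition
\[ N_A=\bigoplus_{J\subset[r]}N_{A,J}, \]
where $\eps_i$ is nilpotent on $N_{A,J}$ for $i\in J$ and invertible for
$i\notin J$. We write $N(J)=N_{J,J}$. One can think of $N(J)$ as the contribution
of the families in which the level has been raised along the roots in $J$.

\begin{lemma}\label{lem_generic}
\begin{enumerate}
\item If $J\subset A$ then $N_{A,J}\cong N(J)$, and otherwise $N_{A,J}=0$.
\item $N(\emptyset)\neq0$.
\item If $k<j\le r$, then $H_k(C^{(j)}(N),\partial)$ has grade at least $s+2$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) If $i\notin J$, then $a_i$ is an isomorphism on the $J$-components, because
$a_ib_i=b_ia_i=\eps_i$. This gives the first assertion. For the second, let
$i\notin A$, and take $w=w_A$ in Lemma \ref{lem_tempered}. By Proposition
\ref{prop_luck}, $\Phi^{|W|}$ annihilates the kernel of $\theta_\beta-q$ on $M$,
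and hence, by flatness, on $N$. On $N_A$, the element $\Phi$ is invertible and
$\theta_\beta-q$ acts as $\eps_i$. So $\eps_i$ is injective on $N_A$.

(2) The module $\cH f$ is finite-dimensional, is killed by $\fz$ and $z_s$, and
contains a spherical vector. It therefore has the trivial character as a
constituent, so $e_1\cH f\neq0$. Pairing with $M$ shows that $N_\emptyset\neq0$.
Hence $N_\emptyset$ has grade $s$, and it equals $N(\emptyset)$ in $\cQ^s$ by (1).

(3) Completion commutes with Tor. If $j=r$, the assertion follows from Proposition
\ref{prop_koszul}(1), Theorem \ref{thm_ihara}(2), \eqref{eq_tor} and
\eqref{eq_ext}. If $j<r$, we apply Proposition \ref{prop_koszul}(2) and Theorem
\ref{thm_ihara}(1), with $a=j+1$, in the same way. They show that
$\Tor_k(N,Y_j/\eta Y_j)$ has grade at least $s+3$. This module contains
$\Tor_k(N,Y_j)/\eta$, so we conclude by Lemma \ref{lem_krull}.
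\end{proof}

\begin{proposition}\label{prop_step}
For $0\leq j\leq r$, we have $N([j])\neq0$.
\end{proposition}
\begin{proof}
The case $j=0$ is Lemma \ref{lem_generic}(2). Suppose that $N([j-1])\neq0$ and
$N([j])=0$, and let $C=C^{(j)}(N)$. Each simple constituent of $C$ in $\cQ^s$ then
admits an index $i\leq j$ for which $\eps_i$ is invertible. The tuples $(c_i)$ for
which $\sum c_i\eps_i$ kills this constituent form a proper subspace of $E^j$. We
can therefore choose $c_i\in E^\times$ such that $\eps=\sum_{i\le j}c_i\eps_i$ is
invertible on $C$ in $\cQ^s$. Since $N$ has no non-zero submodule of grade $>s$,
the element $\eps$ is injective on $C$.

Let $Z_k$ and $Z'_k$ be the kernels of $\partial$ and $d$ on $C_k$. By
\eqref{eq_laplace}, $\eps$ kills both $Z_k\cap Z_k'$ and $C_k/(Z_k+Z'_k)$. The
first of these modules is therefore zero, and the second has grade at least $s+1$.
Let $m_k$ be its length in $\cQ^{s+1}$. As $Z'_j=C_j$, we have $Z_j=0$. Together
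with Lemma \ref{lem_generic}(3), this shows that all of the homology of
$(C,\partial)$ has grade at least $s+2$.

By \eqref{eq_dual} and Lemma \ref{lem_involution}(2), the complex $(C,d)$ is
isomorphic to $R\Hom_{\wh B}((C,\partial),\wh B)[s]$. Its cohomology is filtered by
subquotients of the modules $\Ext^i(H_k(C,\partial),\wh B)$ with $i\geq s+2$. By
(A1), it too has grade at least $s+2$. Thus both complexes are exact modulo modules
of grade $\geq s+2$. Consequently the injective maps
\[ Z_k\xrightarrow{\ d\ }Z'_{k+1}\xrightarrow{\ \partial\ }Z_k \]
have cokernels of lengths $m_k$ and $m_{k+1}$ in $\cQ^{s+1}$. Their composite is
$\eps$.

Let $P$ be a module of grade $\geq s$ on which $\eps$ is invertible in $\cQ^s$. We
define $\ind(P)$ to be the length of $P/\eps P$ minus the length of the kernel of
$\eps$, both taken in $\cQ^{s+1}$. This function is additive and vanishes on
modules of grade $>s$, so it depends only on the image of $P$ in $\cQ^s$. If that
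image is non-zero, then $\ind(P)>0$. To see this, divide $P$ by its $\eps$-power
torsion and apply Lemma \ref{lem_krull}.

We have shown that $\ind(Z_k)=m_k+m_{k+1}$, and exactness gives
$\ind(C_k)=\ind(Z_k)+\ind(Z_{k-1})$. Hence
\[ \sum_k(-1)^kk\ind(C_k)=-\sum_k(-1)^k\ind(Z_k)=0. \]
On the other hand, by Lemma \ref{lem_generic}(1), the left-hand side equals
\[ \sum_{J\subsetneq[j]}\ind(N(J))\sum_{J\subset A\subset[j]}(-1)^{|A|}|A|
=(-1)^j\sum_{J\subset[j],\ |J|=j-1}\ind(N(J)). \]
The terms of the last sum are non-negative, and the term with $J=[j-1]$ is
positive. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
By Lemma \ref{lem_generic}(1), the summand $N([r])$ of $C^{(r)}_r(N)$ is killed by
$\partial$ in $\cQ^s$. Proposition \ref{prop_step} therefore shows that
$H_r(C^{(r)}(N),\partial)\neq0$. By Proposition \ref{prop_koszul}(1) and
\eqref{eq_top}, this module is the completion of $M^{\St}$. Since $t$ annihilates
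$M^{\St}$, the variable $z_s$ acts on it by the scalar $-x(t)$. The completion can
be non-zero only if $x(t)=0$. Thus $x$ factors through $\T^{\St}$.

The reduction of $x$ is continuous, so it factors through the Hecke algebra of the
Steinberg forms of some finite level. That algebra is finite and flat over $\cO$,
and any minimal prime contained in the kernel of the reduction gives the required
$\Pi$.
\end{proof}

\section{Application to congruences between classical forms}

Let $\pi$ and $S$ be as in Theorem \ref{thmB}. Choose a neat tame level $K^p$,
hyperspecial outside $S$, such that $\pi^{K^p}\neq0$. In this section $\cC$ and
$\T$ refer to this level, and $\m\subset\T$ is the maximal ideal determined by
$\pi$. For each open compact subgroup $K'\subset G_p$, the unit ball of $\cC_\m$ is
dual to a non-zero finitely generated projective $\cO[[K']]$-module. Let $G_{F,S}$
be the Galois group of the maximal extension of $F$ unramified outside $S$ and the
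infinite places, and let $\chi$ be the cyclotomic character.

A highest weight $\xi=(\xi_{\tau,i})$, indexed by embeddings $\tau:F\to E$ and by
$i\in[r]$, is called regular if $\xi_{\tau,1}>\dots>\xi_{\tau,r}>0$ for all $\tau$.
We write $V_\xi$ for the corresponding algebraic representation. An automorphic
representation $\pi'$ of regular weight has a generic Arthur parameter. It
therefore transfers, compatibly at every place, to an isobaric sum of self-dual
cuspidal representations \cite{Art13,Ish24,Shi24}. If $\pi'$ is unramified outside
$S$, then by \cite[Theorem 2.1.1]{BLGGT14} and \cite{Car14} there is a semisimple
representation $\rho_{\pi'}:G_{F,S}\to\GL_{2r}(\overline\Q_p)$ with the following
properties:
\begin{itemize}
\item[(G1)] For $u\notin S$, the eigenvalues of geometric Frobenius at $u$ are
$q_u^{r-1/2}$ times those of the Satake parameter of $\pi'_u$. In particular,
$\rho_{\pi'}\cong\rho_{\pi'}^\vee\otimes\chi^{1-2r}$.
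\item[(G2)] $\rho_{\pi'}$ is de Rham, with $\tau$-Hodge--Tate weights
$r-\frac12\pm(\xi_{\tau,i}+r-i+\frac12)$.
\item[(G3)] If $u\mid p$ and $\pi'_u$ is Steinberg, then the monodromy operator of
$\rho_{\pi'}$ at $u$ has a single Jordan block.
\end{itemize}
The locally $V_\xi$-algebraic vectors are dense in $\cC$ for any fixed $\xi$
\cite[\S2]{EP20}. By the Chebotarev density theorem, the traces of the
$\rho_{\pi'}$ are therefore interpolated by a continuous pseudocharacter
$\Tr:G_{F,S}\to\T_\m$.

We first move within $\m$ to a point with large monodromy. Deformations of this kind
are used in \cite{BC11,Tai16}.

\begin{lemma}\label{lem_big}
There is an automorphic representation $\pi_1$ of regular weight, contributing to
$\cC_\m$, such that $\Sym^2\rho_{\pi_1}$ is irreducible.
\end{lemma}
\begin{proof}
Let $\xi$ tend to infinity through the multiples of a regular weight. If $r\geq2$,
we choose this weight so that the integers in (G2) do not form an arithmetic
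progression. Let $K'\subset G_p$ be open compact, and let $o$ be a smooth character
of $K'$ with values in $\{\pm1\}$. Choose an open normal pro-$p$ subgroup
$K''\subset\ker o$ of $K'$. Then $\Hom_{K''}(V_\xi,\cC_\m)$ contains a projective
$\cO[K'/K'']$-lattice. Its character vanishes on $p$-singular elements. At an
element $g\in K'$ of order prime to $p$, reduction modulo $\varpi$ shows that the
character is $\tr(g^{-1}|V_\xi)$ times a number independent of $\xi$. Since $G$ is
adjoint, $\tr(g^{-1}|V_\xi)/\dim V_\xi\to0$ if $g\neq1$. Hence
\begin{equation}\label{eq_asymp}
\dim\Hom_{K'}(V_\xi\otimes o,\cC_\m)/\dim V_\xi\to c/\operatorname{vol}(K'),
\end{equation}
where $c>0$ depends on neither $K'$ nor $o$.

Fix a place $u\mid p$, and fix levels at the other places above $p$. Take the
alternating sum of \eqref{eq_asymp} over the stabilisers of representatives for the
facets of the building of $G(F_u)$, with their orientation characters. The limit is
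non-zero, because the Euler--Poincar\'e measure is non-zero. The only unitary
representations of $G(F_u)$ which contribute to the sum are the trivial and
Steinberg representations \cite[\S2]{Kot88}. Strong approximation rules out the
trivial one, as $\xi\neq0$. For large $\xi$, we thus obtain $\pi_1$ with
$\pi_{1,u}$ Steinberg.

By (G3), $\rho_{\pi_1}$ is irreducible, and the Lie algebra of the Zariski closure
of its image contains a nilpotent element with a single Jordan block. The pairing in
(G1) is then alternating. By Dynkin's classification, the derived subalgebra is
either $\fsp_{2r}$ or a principal $\mathfrak{sl}_2$ (see \cite[11.6]{Kat88}). If
$r\geq2$, the second possibility is excluded by the Hodge--Tate weights. So
$\Sym^2\rho_{\pi_1}$ is irreducible.
\end{proof}

\begin{proposition}\label{prop_disc}
After enlarging $E$, there is a closed polydisc $\mathcal U$ of dimension $r$ and a
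continuous analytic family of representations $\rho_y:G_{F,S}\to\GSp_{2r}$, for
$y\in\mathcal U$, of multiplier $\chi^{1-2r}$, with the following properties:
\begin{enumerate}
\item For each $y$, the trace of $\rho_y$ is the specialisation of $\Tr$ at the
eigenvalues of a non-zero eigenform in $\cC_\m\otimes\overline\Q_p$.
\item $\rho_0$ has infinite projective image, and its adjoint representation
$\fsp_{2r}$ is absolutely irreducible.
\item The map from the tangent space of $\mathcal U$ at $0$ to
$H^1(G_{F,S},\fsp_{2r})$ is injective.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose elements $g_i\in G_{F,S}$ whose images form a basis of the matrix algebra of
$\Sym^2\rho_{\pi_1}$, and let
\[ t=\det\big(\Tr(g_ig_j)^2+\Tr((g_ig_j)^2)\big)_{i,j}\in\T_\m. \]
Then $t$ is non-zero at $\pi_1$, and the symmetric square is absolutely irreducible
wherever $t$ is non-zero. Let $K'\subset G_p$ be hyperspecial. The space $\cC_\m$ is
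a direct summand of a finite sum of copies of the space of continuous functions on
$K'$, so its $K'$-algebraic vectors are dense. Hence $t$ is non-zero at some
automorphic representation $\pi_2$ which is unramified above $p$.

We now use the reduced eigenvariety of tame level $K^p$ \cite{Eme06,Loe11}. It is
equidimensional of dimension $r[F:\Q]$ and locally finite over weight space. Each of
its points is the system of eigenvalues of a non-zero $p$-adic automorphic form, and
classical points of regular weight accumulate Zariski densely at every classical
point. Near a point attached to $\pi_2$, we can therefore choose a classical point of
regular weight at which $t\neq0$ and the weight map is \'etale. After enlarging $E$,
a small neighbourhood of this point is a polydisc centred there, over which $\Tr$ is
the trace of a representation. By (G1) and absolute irreducibility, this
representation preserves a pairing of multiplier $\chi^{1-2r}$, which is unique up
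to scalars. The pairing is alternating, since the symmetric square is irreducible.
This gives (1), and (2) follows using (G2).

The Sen polynomials of a family are analytic and commute with base change
\cite{Sen88}. By the density of classical points, their roots are given by the
formula in (G2), where the $\xi_{\tau,i}$ are now the logarithmic coordinates on
weight space. At the centre of the polydisc, these roots are simple and the
$\xi_{\tau,i}$ are local coordinates. A non-zero tangent vector thus changes a Sen
polynomial to first order, and gives a non-trivial deformation. We take
$\mathcal U$ to be an $r$-dimensional coordinate slice.
\end{proof}

\begin{lemma}\label{lem_roots}
Let $\phi=(\phi_1,\dots,\phi_r)$ be analytic functions on $\mathcal U$ with an
isolated common zero at $0$. Then every $r$-tuple sufficiently close to $\phi$ has a
common zero in $\mathcal U(\overline\Q_p)$.
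\end{lemma}
\begin{proof}
After shrinking and rescaling, $\mathcal U$ is the unit polydisc and $0$ is the only
zero. By the Nullstellensatz, for large $m$ the coordinates are topologically
nilpotent on $\mathcal V=\{|\phi|\leq|\varpi|^m\}$. The map $\varpi^{-m}\phi$ from
$\mathcal V$ to the unit polydisc is therefore finite. If
$|\phi'-\phi|<|\varpi|^m$, then $\varpi^{-m}\phi'$ has the same reduction, so it is
also finite \cite[\S6.3.5]{BGR84}. It is surjective for dimension reasons.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
With notation as in Proposition \ref{prop_disc}, write
\[ \rho_y(g)=\Big(1+\sum_{i=1}^ry_i\kappa_i(g)+\cdots\Big)\rho_0(g). \]
The cocycles $\kappa_i$ take values in $\fsp_{2r}$, and their classes are linearly
independent. Let $\mathcal N$ be the kernel of $\rho_0\times\chi$. The $p$-adic Lie
group $G_{F,S}/\mathcal N$ has reductive Lie algebra. By Proposition
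\ref{prop_disc}(2), the projection of this Lie algebra to $\fsp_{2r}$ spans
$\fsp_{2r}$. Whitehead's lemma then gives $H^1(G_{F,S}/\mathcal N,\fsp_{2r})=0$.

The restrictions of the $\kappa_i$ to $\mathcal N$ are therefore linearly
independent equivariant homomorphisms. By Schur's lemma, the image of
$(\kappa_i):\mathcal N\to\fsp_{2r}^r$ spans the target. This image is a subgroup, so
it is Zariski dense. Now consider the $r$-tuples in $\fsp_{2r}$ of which no
non-trivial $\overline\Q_p$-linear combination is nilpotent. They form a Zariski
open set, which contains any basis of a Cartan subalgebra. We can thus choose
$g_0\in\mathcal N$ such that $(\kappa_i(g_0))$ is such a tuple.

For $g\in G_{F,S}$, let $\phi(g,y)$ be the $r$-tuple of coefficients of
$X^{2r-1},\dots,X^r$ in
\[ \det(X-\rho_y(g))-\prod_{i=0}^{2r-1}(X-\chi(g)^{-i}). \]
Both terms are characteristic polynomials of symplectic similitudes with the same
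multiplier, so they are equal if $\phi(g,y)=0$. In particular, $\phi(g_0,y)=0$ if
and only if $\rho_y(g_0)$ is unipotent. The origin is an isolated point of this
locus. Otherwise the locus would contain a non-constant formal arc through $0$, and
the leading term of $\rho_y(g_0)-1$ along the arc would be a nilpotent non-trivial
combination of the $\kappa_i(g_0)$.

By Lemma \ref{lem_roots}, $\phi(g,\cdot)$ has a zero for every $g$ in an open
neighbourhood of $g_0$. By the Chebotarev density theorem, this neighbourhood
contains a geometric Frobenius element at $v$ for all $v\notin S$ in a set of
positive density. For such a place $v$, there is a point $y$ at which the
eigenvalues of Frobenius are $1,q,\dots,q^{2r-1}$. By (G1), the eigenform attached
to $y$ has the Satake parameter of the trivial representation at $v$. Its eigenvalues
are congruent to those of $\pi$. We replace the level at $v$ by an Iwahori subgroup
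and apply Theorem \ref{thmA} to obtain $\Pi$.
\end{proof}

\end{document}
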